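\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\bR{\mathbf{R}}
\def\bS{\mathbf{S}}
\def\bT{\mathbf{T}}
\def\bZ{\mathbf{Z}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\bM{\mathbf{M}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\cE{\mathcal{E}}
\def\a{\alpha}
\def\de{\delta}
\def\eps{\epsilon}
\def\th{\theta}
\def\si{\sigma}
\def\om{\omega}
\def\d{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\indc{\mathbf{1}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}

\title[Global Boltzmann-Grad limit in a thin periodic box]{A global Boltzmann-Grad limit with large data\\ for hard spheres in a thin periodic box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ hard spheres in a flat torus with one side of length $1$ and $d-1$ sides of small length $\ell$, the density and the diameter being linked by the Boltzmann-Grad relation. Let $N\to\infty$, and let $\ell\to0$ fast enough. We prove that the empirical measure approaches the set of weak solutions of the nonlinear, spatially inhomogeneous Boltzmann equation in one space variable. This holds on every time interval and for every initial density with finite energy and entropy. The dynamics is Newtonian, the collision kernel is not truncated, and no regular solution is assumed to exist. The limiting solutions have integrable collision terms, satisfy the H Theorem, and coincide with the regular solution as long as there is one. The first part of the proof identifies the limit $\ell\to0$ at fixed $N$. As for the periodic Lorentz gas, it is a Markov process on an extended phase space. The second part shows that the additional variables disappear as $N\to\infty$. The rate at which $\ell$ must vanish is not made explicit.
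\end{abstract}

\maketitle

\section{Hard spheres in a thin periodic box}

Let $d\ge2$ and $\bT=\bR/\bZ$. Positions are written $(x,y)\in\bR\times\bR^{d-1}$ and velocities $v=(u,w)$; other vectors are split as $g=(g_1,g^\perp)$. Consider $N$ identical spheres of diameter $a$ in the flat torus
$$
\bT\times(\bR/\ell\bZ)^{d-1}.
$$
They move freely until two centers are separated by a vector $a\om$ with $\om\in\bS^{d-1}$. The two velocities $v,v_*$ then become
\begin{equation}\label{Coll}
v'=v-(g\cdot\om)\om,\qquad v'_*=v_*+(g\cdot\om)\om,\qquad\hbox{where }g=v-v_*.
\end{equation}
This defines the motion for almost every initial state \cite{Alexander}. We always assume that
\begin{equation}\label{Scaling}
a=\eps\ell,\qquad N\eps^{d-1}=1,\qquad \eps\le\tfrac18 .
\end{equation}
Thus the number density $N/\ell^{d-1}$ multiplied by $a^{d-1}$ equals $1$, which is the Boltzmann-Grad relation. The mean free path is comparable to the long side of the box, and each short side measures $N^{1/(d-1)}$ diameters.

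Let $f_0$ be a probability density on $\bT\times\bR^d$ such that
\begin{equation}\label{Data}
\iint f_0\,(|v|^2+|\ln f_0|)\,dxdv<\infty .
\end{equation}
At time $0$ we draw the $(x_i,v_i)$ independently with density $f_0$ and the $y_i$ uniformly, and we condition on the absence of overlaps. There is no other randomness. We are interested in the empirical measure
$$
\pi^N_t=\frac1N\sum_{i=1}^N\de_{(x_i(t),v_i(t))},
$$
which should be governed by the Boltzmann equation
\begin{equation}\label{Boltz}
(\d_t+u\d_x)f=Q^+(f)-Q^-(f),\qquad f|_{t=0}=f_0,
\end{equation}
$$
Q^+(f)=\iint f'f'_*\,(g\cdot\om)_-d\om dv_*,\qquad Q^-(f)=\iint ff_*\,(g\cdot\om)_-d\om dv_* .
$$
Here $f_*,f',f'_*$ are the values of $f(t,x,\cdot)$ at $v_*,v',v'_*$.

Periodicity is known to be an obstruction to equations of this type. The relative motion of two spheres in a flat torus is a periodic Lorentz gas, and no linear Boltzmann equation describes its Boltzmann-Grad limit \cite{Golse}. The correct limit, found by Caglioti and Golse \cite{CG} and by Marklof and Str\"ombergsson \cite{MS}, lives on a larger phase space. For many spheres, Lanford \cite{Lanford} derived the nonlinear Boltzmann equation for short times, and Illner and Pulvirenti \cite{IP} did so for all times near vacuum. Deng, Hani and Ma reached long times, in $\bR^d$ \cite{DHM1} and in the cubic torus \cite{DHM2}; see \cite{Hua,DJW} for extensions. Their theorems assume that the Boltzmann equation has a solution bounded by a Gaussian on the whole time interval. For large inhomogeneous data this is not known, and the global solutions at our disposal are those of DiPerna and Lions \cite{DL}.

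Global derivations that do not rest on such an assumption have been obtained for \emph{stochastic} particle systems. Caprino and Pulvirenti \cite{CP} and Rezakhanlou and Tarver \cite{RT} treated one-dimensional models in which particles that meet collide with a small probability. Rezakhanlou \cite{Reza} obtained renormalized solutions from a stochastic variant of hard spheres.

The present paper obtains such a result for deterministic hard spheres. To our knowledge, it is the first derivation of a spatially inhomogeneous Boltzmann equation from Newton's laws that holds for large data and all times without assuming a regular solution. It has two limitations. The limiting density depends on one space variable only. Moreover, $\ell$ must be smaller than a threshold $\ell_N$ that we do not estimate, so that the limit is in substance an iterated one. The cubic box is not covered.

The results are stated in the next two sections. Section 2 describes the limit $\ell\to0$ at fixed $N$. Section 3 contains the main theorem, on the limit $N\to\infty$. The remaining sections give the proofs.

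\section{Main Results I: The Limit of a Thin Box}

\subsection{Scattering by a grating}

Two spheres can touch only when $|x_i-x_j|\le a$. Measured in units of $\ell$, their relative position then moves among the balls of radius $\eps$ centered at the points of $\{0\}\times\bZ^{d-1}$. We call this array the \emph{grating}.

An incoming ray is given by its direction $\th\in\bS^{d-1}$, with $\th_1\ne0$, and by the point $(0,\xi)$ where its straight prolongation meets the plane $x=0$. We call $\xi\in\bT^{d-1}$ its \emph{mark}. The ray is \emph{regular} if it has no tangency and leaves the slab $|x|\le\eps$ after finitely many reflections. Its outgoing direction and mark are then denoted by
$$
(\si,\xi')=S(\th,\xi).
$$
Let $k(\th,d\si)$ be the law of $\si$ for uniformly distributed $\xi$, restricted to the rays with at least one reflection, and let $p(\th)$ be its total mass. Let $b(\th,d\si)$ be the image of $(\th\cdot\om)_-d\om$ under $\om\mapsto\th-2(\th\cdot\om)\om$. Its total mass $c_d$ does not depend on $\th$. Norms of measures are total variation norms, and statements about $k$ hold for a.e. $\th$.

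\begin{Lem}\label{L-Grating}
a) The regular rays form an open set of full measure. The map $S$ is smooth there, preserves $|\th_1|d\th d\xi$, and satisfies
$$
S(-\si,\xi')=(-\th,\xi),\qquad S(-\th,-\xi)=(-\si,-\xi').
$$
Near a regular ray with at least one reflection, $\xi\mapsto\si$ is a local diffeomorphism.

b) One has $p(\th)\le c_d/(N|\th_1|)$. For each $\de>0$,
$$
\sup_{|\th_1|\ge\de}\big\|N|\th_1|\,k(\th,\cdot)-b(\th,\cdot)\big\|\to0\quad\hbox{as }N\to\infty .
$$

c) There is $C=C(d)$ such that $k(\th,\{|\si_1|\le2|\th_1|\})\le C(\eps+|\th_1|)\,p(\th)$.
\end{Lem}

Statement c) concerns rays almost parallel to the grating. Such rays may be reflected many times, and b) does not describe them.

\subsection{The limiting dynamics}

The state of the \emph{crossing process} consists of
$$
z=(x_i,v_i)_{i\le N}\in(\bT\times\bR^d)^N,\qquad (\xi_{ij},\a_{ij})\in\bT^{d-1}\times\bT^{d-1}\quad(i<j).
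$$
Initially the $\xi_{ij},\a_{ij}$ are uniform, independent, and independent of $z$. The particles move by $\dot x_i=u_i$. A \emph{crossing} occurs when $x_i=x_j$ for some $i<j$. One then sets $g=v_i-v_j$, $\th=g/|g|$, and computes $(\si,\xi')=S(\th,\xi_{ij})$.
\begin{itemize}
\item If the ray has no reflection, the crossing is a \emph{miss}. The only change is that $\xi_{ij}$ becomes $\xi_{ij}+\a_{ij}$.
\item Otherwise the crossing is a \emph{collision}. The relative velocity $g$ becomes $|g|\si$, and $v_i+v_j$ is unchanged. A new $\a_{ij}$ is drawn, and $\xi_{ij}$ becomes $\xi'+\a_{ij}$. For every other pair containing $i$ or $j$, both variables are drawn anew. All draws are uniform and independent.
\end{itemize}
A \emph{flight} is the part of the trajectory of one particle between two of its collisions, or between a collision and an end of the time interval. The two flights created by a collision are \emph{twins}.

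The marks at which two given flights cross form an orbit of a rotation of $\bT^{d-1}$. When $d=2$, the number of crossings before they collide is the time that a circle rotation takes to hit an interval. This is the situation analyzed in \cite{CG} by means of the three-gap theorem. In particular $z$ alone is not a Markov process.

Let $\bM$ be the infinite measure on trajectories obtained by distributing the initial $z$ according to Lebesgue measure. The \emph{flux measure} is $|u_i-u_j|$ times Lebesgue measure on each hypersurface $\{x_i=x_j\}$.

\begin{Lem}\label{L-Rev}
a) For $\bM$-a.e. trajectory, each interval $[0,t]$ contains finitely many crossings. Each of them involves a single pair and a regular ray.

b) On each interval $[0,t]$, the measure $\bM$ is invariant under time reversal, with $v\mapsto-v$ and $(\xi,\a)\mapsto(\xi-\a,-\a)$. In particular $\bM(z(t)\in E)=|E|$.

c) The $\bM$-integral of the number of crossings in $[0,t]$ whose incoming state $z$ lies in $E$ is at most $t$ times the flux measure of $E$.
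\end{Lem}

\begin{Thm}\label{T-Thin}
Fix $N$, $T>0$, $\de>0$, and a probability density $F$ on $(\bT\times\bR^d)^N$. Start the hard spheres with $z$ of density $F$ and uniform $y_i$, conditioned on the absence of overlaps. Start the crossing process $(\bar x_i,\bar v_i)$ with density $F$. For all sufficiently small $\ell$, the two can be coupled so that, with probability at least $1-\de$, at each time $t\le T$ one has
$$
|x_i(t)-\bar x_i(t)|+|v_i(t)-\bar v_i(t)|\le\de
$$
for all but at most two indices $i$.
\end{Thm}

The two exceptional indices belong to the pair which is crossing near time $t$.

\section{Main Results II: The Boltzmann Equation}

\subsection{Weak solutions}

Set $H(f)=\iint f\ln f\,dxdv$ and
$$
D(f)=\tfrac14\int\!\!\!\iiint(f'f'_*-ff_*)\ln\frac{f'f'_*}{ff_*}\,(g\cdot\om)_-\,d\om dv_*dvdx .
$$
Let $\cS_T(f_0)$ be the set of nonnegative $f\in C([0,T];L^1(\bT\times\bR^d))$ with the following properties:
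\begin{enumerate}
\item $Q^\pm(f)\in L^1([0,T]\times\bT\times\bR^d)$, and (\ref{Boltz}) holds in the sense of distributions;
\item mass and momentum are conserved, and $\iint|v|^2f_t\le\iint|v|^2f_0$ for all $t\le T$;
\item the H Theorem holds in the form $H(f_t)+\int_0^tD(f_s)ds\le H(f_0)$ for all $t\le T$.
\end{enumerate}
Because of (1), these solutions need no renormalization. Weak solutions in one space variable were studied by Cercignani \cite{Cer95,Cer05}. We do not use an existence theorem: existence comes out of the proof.

\subsection{The global derivation}

Let $\mathrm{dist}$ be the bounded Lipschitz distance between probability measures on $\bT\times\bR^d$.

\begin{Thm}\label{T-Main}
Let $d\ge2$ and let $f_0$ satisfy (\ref{Data}). There is a sequence $\ell_N>0$ with the following property. For every $T>0$ the set $\cS_T(f_0)$ is not empty, and the hard sphere system with $0<\ell\le\ell_N$ and the scaling (\ref{Scaling}) satisfies
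$$
\inf_{f\in\cS_T(f_0)}\ \sup_{0\le t\le T}\mathrm{dist}(\pi^N_t,f_t)\to0\quad\hbox{in probability as }N\to\infty .
$$
\end{Thm}

We do not know whether $\cS_T(f_0)$ is always a single point. In three space variables, nonuniqueness of renormalized solutions has been announced in \cite{OAI}.

\subsection{Regular solutions}

\begin{Thm}\label{T-Unique}
Suppose that (\ref{Boltz}) has a nonnegative solution $\tilde f\in C([0,T];L^1)$ with bounded energy such that
\begin{equation}\label{Reg}
\int_0^T\sup_x\int(1+|v|^3)\tilde f(t,x,v)\,dv\,dt<\infty .
\end{equation}
Then $\cS_T(f_0)=\{\tilde f\}$. Consequently, in the setting of Theorem \ref{T-Main}, $\pi^N_t\to\tilde f_t$ in probability, uniformly on $[0,T]$. For each $j$, the law of $(x_i(t),v_i(t))_{i\le j}$ converges weakly to $\tilde f_t^{\otimes j}$.
\end{Thm}

\subsection{Method}

Theorem \ref{T-Thin} is an equidistribution statement for the marks. Each mark influences the following ones with an amplification $1/\ell$. We avoid this instability by taking the outgoing directions as coordinates and treating the collision conditions as constraints. The least action principle shows that these constraints are nondegenerate.

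The main step towards Theorem \ref{T-Main} is to show that the crossing process has $O(N)$ collisions. We use Bony's interaction functional \cite{Bony} together with an entropy bound, a combination due to Cercignani \cite{Cer95} at the level of the equation. Bony's functional does not see small relative velocities, and we control these with a second functional, homogeneous of degree zero. Once the number of collisions is bounded, the product $ff_*$ is identified by counting intersections of straight segments. The use of the empirical collision flow and of exponential martingales follows the large deviation theory of Kac's model; see \cite{BBBO}.

\section{The grating and the crossing process:\\ proofs of Lemmas \ref{L-Grating} and \ref{L-Rev}}

\subsection{Proof of Lemma \ref{L-Grating}}

a) Modulo $\bZ^{d-1}$ the slab has finite volume. The billiard flow preserves the Liouville measure, whose flux through the faces of the slab is $|\th_1|d\th d\xi$. Hence almost every entering ray leaves, and $S$ preserves this flux. Rays with a tangency form a null set. The balls are at least $3/4$ apart, so that there are finitely many reflections in finite time. Openness and smoothness follow. The two identities express time reversal and central symmetry.

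The last assertion is the dispersing property (see \cite{BCST}). The rays with a given direction form a flat front. A nontangential reflection on a ball adds a positive definite form to the curvature $B$ of a front, and a free flight changes $B$ into $B(I+tB)^{-1}$. The outgoing front is therefore strictly convex, and its normal $\si$ is a local coordinate on it.

b) Parametrize the reflected rays by the normal $\om$ at their first reflection. Then $|\th_1|d\xi=\eps^{d-1}(\th\cdot\om)_-d\om$, so that
\begin{equation}\label{Lit}
N|\th_1|\,p(\th)=\int_{\Omega(\th)}(\th\cdot\om)_-d\om\le c_d ,
\end{equation}
where $\Omega(\th)$ is the set of normals that are not hidden by another ball. A line whose direction has first component at least $8\eps$ in modulus has length at most $1/4$ in the slab, and meets at most one ball. Thus, if $|\th_1|\ge8\eps$, no normal is hidden, and there is no second reflection unless the reflected direction satisfies $|\si_1|<8\eps$. The norm in b) is then at most $2\varpi(8\eps)$, where
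$$
\varpi(s)=\sup_\th b(\th,\{|\si_1|\le s\}).
$$
The quantity under the supremum is upper semicontinuous in $\th$. It decreases to $0$ as $s\to0$, because the quadratic form $\th_1|\om|^2-2(\th\cdot\om)\om_1$ does not vanish identically. By Dini's theorem $\varpi(s)\to0$.

c) We may assume $|\th_1|\le1/2$. After the first reflection, the first component of the direction is $\th_1+2|\th\cdot\om|\om_1$. Suppose that $|\th\cdot\om||\om_1|>2|\th_1|$. Then this component has the sign of $\om_1$ and modulus larger than $2|\th_1|$, so the ray moves away from the plane $x=0$. Any later reflection takes place on the same side of that plane and increases the modulus. Hence $|\si_1|>2|\th_1|$.

The remaining normals satisfy
$$
\int(\th\cdot\om)_-\indc_{|\th\cdot\om||\om_1|\le2|\th_1|}\,d\om\le C|\th_1| .
$$
Indeed, where $|\th\cdot\om|\ge1/4$ one has $|\om_1|\le8|\th_1|$, and where $|\om_1|\ge1/4$ the integrand is at most $8|\th_1|$. The region where both are less than $1/4$ is empty if $d=2$. If $d\ge3$, the pair $(\th\cdot\om,\om_1)$ has a bounded density in that region, and the bound follows by integrating first in $\om_1$.

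On the other hand, the lines that meet the ball centered at $0$ have their marks in an ellipsoid of $\bR^{d-1}$ with semi-axes $\eps,\dots,\eps,\eps/|\th_1|$. The part of it lying in $\{|\xi|<1/2\}$ embeds in $\bT^{d-1}$. Therefore $p(\th)\ge c\eps^{d-2}\min(1,\eps/|\th_1|)$, that is,
$$
N|\th_1|p(\th)\ge c\min(1,|\th_1|/\eps).
$$
Dividing the two estimates and using (\ref{Lit}) gives c).

\subsection{Proof of Lemma \ref{L-Rev}}

Consider the trajectories with a given finite list of regular crossings in $[0,t]$. Such a trajectory is a function of its initial state and of the variables drawn at its collisions. It produces a final state and an equal number of discarded variables. Up to the substitution stated in b), these are the initial state and the draws of the reversed trajectory, by Lemma \ref{L-Grating} a).

This correspondence preserves Lebesgue measure. Indeed, free motion carries Lebesgue measure to the product of $dt$ and the flux measure, and back. A crossing preserves the product of the flux measure and $d\xi$, by Lemma \ref{L-Grating} a). The shears $\xi\mapsto\xi+\a$ and the exchanges of variables preserve Haar measure.

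Apply this with the trajectory stopped just before its $c$-th crossing. Given the time and the state at that moment, different values of $c$ correspond to disjoint events for the reversed process. Summing over $c$ proves c) for the crossings that are preceded by finitely many regular ones. The same argument applies to sets that involve the marks. Thus null sets of the hypersurfaces are almost surely avoided, and by induction every crossing is regular and involves a single pair. The flux measure of a set of bounded energy is finite, which proves a). Then b) and c) follow.

\section{Equidistribution of the marks: a proof of Theorem \ref{T-Thin}}

\subsection{Coordinates on histories}

A \emph{history} is a trajectory of the crossing process on $[0,T]$ as in Lemma \ref{L-Rev} a), with no crossing at times $0$ and $T$. Its \emph{pattern} is the ordered list of the pairs that cross, with the indication of which crossings are collisions. A \emph{link} is a pair of flights that cross at least once; for twins, the collision that creates them is not counted.

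To each link we attach its variable $\a$ and, unless its flights are twins, the mark of its last crossing. Let $\eta=(\eta_j)$ be the list of all these elements of $\bT^{d-1}$. Replacing the first mark of a link by the last one preserves Haar measure. Hence the histories with a given pattern are parametrized by an open set of points $(z,\eta)$, where $z$ is the initial state. On the disjoint union $\cX$ of these open sets, the law of the process is $\bP=F(z)dzd\eta$.

Each collision $c$ is the last crossing of a link. Let $\eta_c$ be the last mark of that link, or its variable $\a$ if its flights are twins. In the second case the mark of the collision is $\xi'+l\a$, where $l\ge1$ is an integer and $\xi'$ comes from an earlier collision. By Lemma \ref{L-Grating} a), the outgoing direction $\si_c$ is a local diffeomorphic function of $\eta_c$ when $z$ and the variables of the earlier collisions are fixed. Near a given history we can therefore use the coordinates
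$$
q=(z,(\si_c)_c)\qquad\hbox{and}\qquad\eta',
$$
where $c$ runs through the collisions and $\eta'$ lists the other $\eta_j$. One has $\eta_c=\Xi_c(q)$, with $\Xi_c$ smooth and independent of the later collisions, and
\begin{equation}\label{Jac}
dz\,d\eta=J(q)\,dq\,d\eta',\qquad J=\prod_c\Big|\det\frac{\d\Xi_c}{\d\si_c}\Big| .
\end{equation}

All velocities and crossing times are real analytic functions of $q$. Give particle $i$ the transverse displacement $\int_0^tw_i\,ds$. To each $\eta_j$ we associate an analytic function $Z_j(q)\in\bR^{d-1}$, as follows.
\begin{itemize}
\item If $\eta_j$ is the variable $\a$ of a link with relative velocity $g$, then $Z_j=g^\perp/|g_1|$.
\item If $\eta_j$ is the last mark of a link, then $Z_j$ is the difference of the transverse displacements of the two particles at that crossing.
\end{itemize}

\subsection{Two properties of the functions $Z_j$}

\begin{Lem}\label{L-Subm}
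The map $q\mapsto(Z_c)_c$, where $c$ runs through the collisions, is a submersion.
\end{Lem}

\begin{proof}
Let $Y_c$ be the difference of the transverse displacements at collision $c$. Either $Y_c=Z_c$, or the colliding flights are twins created at a collision $c'$ and $Y_c=Y_{c'}+lZ_c$ with $l\ge1$. It is therefore enough to realize arbitrary variations $\dot Y_c$.

For each collision introduce unknowns $\dot t_c\in\bR$ and $\dot X_c\in\bR^d$. They stand for the variation of its time, and $\dot X_c\pm\frac12(0,\dot Y_c)$ stand for the variations of the two positions. At times $0$ and $T$ all variations are set to zero. A flight $A$ of duration $\tau_A>0$ and velocity $v_A$ then has the velocity variation
$$
\dot v_A=\frac{\Delta_A\dot X-v_A\,\Delta_A\dot t}{\tau_A},
$$
where $\Delta_A\dot X$ and $\Delta_A\dot t$ are the differences between the variations at its two ends.

The function $\sum_A\tau_A|\dot v_A|^2$ is a nonnegative quadratic polynomial in the unknowns, so it has a minimizer. Stationarity in $\dot X_c$ and in $\dot t_c$ gives
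$$
\sum_{A\ \rm entering\ \it c}\dot v_A=\sum_{A\ \rm leaving\ \it c}\dot v_A,
\qquad
\sum_{A\ \rm entering\ \it c}v_A\cdot\dot v_A=\sum_{A\ \rm leaving\ \it c}v_A\cdot\dot v_A .
$$
These are the linearized laws of conservation of momentum and energy. Hence the $\dot v_A$ come from a variation of the initial velocities and of the $\si_c$. By induction on $c$, this variation of $q$ changes the time of collision $c$ by $\dot t_c$, and $Y_c$ by $\dot Y_c$.
\end{proof}

\begin{Lem}\label{L-Indep}
If $m_j\in\bZ^{d-1}$ are not all zero, then $\sum_jm_j\cdot Z_j$ is not constant on any open set.
\end{Lem}

\begin{proof}
Call a link active if one of its coefficients $m_j$ is not zero. Suppose first that some active link contains a flight created by a collision, and let $c$ be the latest such collision. Its outgoing velocities are $(U\pm\rho\si_1,W\pm\rho\si^\perp)$, where $\si=\si_c$ and $\rho>0$.

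With the marks of the earlier collisions fixed, the map from the initial state to the time and incoming state of $c$ is a local diffeomorphism, by the proof of Lemma \ref{L-Rev}. Thus for a dense set of $q$ the following holds at the time of $c$, for all flights $B,B'$ of the other particles:
\begin{equation}\label{Generic}
x_B-x_c\notin\mathbf{Q},\qquad u_B+u_{B'}\ne2U,\qquad u_B\ne u_{B'}\hbox{ if }B\ne B'.
\end{equation}
Fix such a point and let only $\si$ vary. Active links that contain no flight created at $c$ contribute constants.

Consider a link between the new flight $\pm$ and an older flight $B$. Its last crossing occurs at time $D_B/(U-u_B\pm\rho\si_1)$ after $c$, where $D_B\equiv x_B-x_c$ modulo $1$. Its contribution is therefore
$$
\hbox{const}+\lambda_{B,\pm}\cdot\frac{W-w_B\pm\rho\si^\perp}{U-u_B\pm\rho\si_1}.
$$
Here $\lambda_{B,\pm}$ equals $D_Bm+m'$, where $m$ and $m'$ are, up to sign, the two coefficients of the link. Since $D_B$ is irrational, $\lambda_{B,\pm}\ne0$ if the link is active. The link between the twins, if present, contributes $\lambda_0\cdot\si^\perp/\si_1$, with $\lambda_0\neq0$ if it is active.

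If the sum is constant on an open subset of the sphere, it is constant wherever it is defined, as one sees by clearing denominators. Taking the part that is odd in $\si^\perp$, we find
$$
\frac{\lambda_0}{\si_1}+\sum_{B,\pm}\frac{\lambda_{B,\pm}}{\si_1\mp(u_B-U)/\rho}=0
$$
for all but finitely many $\si_1\in(-1,1)$. By (\ref{Generic}) the poles are distinct. So all the $\lambda$ vanish, a contradiction.

If all active links join initial flights, choose a particle $i$ that belongs to one of them. The gradient of the sum with respect to the initial $w_i$ is $\sum_k\lambda_{ik}/(u_i-u_k)$, with $\lambda_{ik}$ of the same form as above. For generic initial data this is a nonzero rational function of $u_i$.
\end{proof}

\subsection{Trajectories of the spheres}

An \emph{encounter} of two spheres is a maximal time interval on which $|x_i-x_j|\le a$. If there is no other encounter at the same time, their relative position divided by $\ell$ follows a ray of the grating, which has a mark. While their relative velocity $g$ is unchanged, their successive marks differ by
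$$
\a=\frac{g^\perp}{\ell|g_1|}\quad\hbox{modulo }\bZ^{d-1}.
$$
After a reflected ray with outgoing mark $\xi'$, the next mark is $\xi'+\a$. These are the rules of the crossing process. Thus a trajectory with finitely many disjoint regular encounters has a \emph{record}, which consists of a pattern and a point $(z,\eta)$.

Fix a history and a small neighborhood $\mathcal U\times\mathcal U'$ of it in the coordinates $(q,\eta')$. Write the initial transverse positions as $\ell\hat y$, and fix $\hat y$. For $q\in\mathcal U$, define a broken trajectory in the box as follows. The particles move freely. At each collision $c$ of the pattern, at the moment when the two $x$-coordinates coincide, the velocities change as prescribed by $\si_c$. At the same moment the relative position jumps by $\ell\Delta_c(q)$, the center of mass being fixed. The vector $\Delta_c(q)$ is the shift between the incoming and outgoing straight lines of the ray which produces $\si_c$ in the history $q$, both lines being parametrized by the length traveled. It is smooth in $q$.

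The broken trajectory depends smoothly on $(q,\ell)$ up to $\ell=0$. Hence its variables $\eta_j$ are, modulo $\bZ^{d-1}$,
\begin{equation}\label{Marks}
\ell^{-1}Z_j(q)+E_j(q,\hat y,\ell),
\end{equation}
where $E_j$ and all its $q$-derivatives are bounded uniformly in $\hat y$ and $\ell$. For a collision $c$, the functions $Z_c$ and $E_c$ depend only on $z$ and on the earlier collisions. Put
$$
\Phi=(\ell^{-1}Z_c+E_c-\Xi_c)_c ,
$$
and let $\Phi'$ be the list of the remaining functions (\ref{Marks}).

Suppose that $\Phi(q)$ has integer components and that $\Phi'(q)\in\mathcal U'$. Then, by induction on the crossings, each collision of the broken trajectory has exactly the mark that produces $\si_c$, and each miss has a mark that avoids the balls. Each crossing is transversal and involves a single pair. So, for small $\ell$, the encounters last a time $O(\ell)$, they are disjoint, and there are no others. Inserting the rays of the grating at the collisions, we obtain the true trajectory of the spheres starting from $(z,\ell\hat y)$. Its record is $(q,\Phi'(q))$. It is $O(\ell)$-close to the history with that record, except for the velocities of the two particles near a crossing.

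Let $\psi(q)\ge0$ and $\chi(\eta')\ge0$ be smooth and compactly supported in $\mathcal U$ and $\mathcal U'$. The matrix $\d\Phi/\d\si$ is block triangular, and the modulus of its determinant is $J$. Therefore the integral of $F\psi\chi$ over the initial states $z$ of the trajectories just constructed is
\begin{equation}\label{Iell}
I_\ell(\chi)=\int F(z)\,\psi(q)\,\chi(\Phi'(q))\,J(q)\sum_{l}\de(\Phi(q)-l)\,dq ,
\end{equation}
where $l$ runs through the integer vectors. No initial state is counted twice, since it has only one trajectory.

\subsection{Passing to the limit}

Assume first that $F$ is smooth. We claim that
\begin{equation}\label{LimI}
I_\ell(\chi)\to\int F\psi J\,dq\int\chi\,d\eta'\quad\hbox{as }\ell\to0 .
\end{equation}
Formula (\ref{Iell}) defines $I_\ell$ as a positive measure on the whole torus of the variable $\eta'$. It is thus enough to take $\chi(\eta')=e^{2\pi im'\cdot\eta'}$. By Poisson's formula,
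$$
I_\ell(\chi)=\sum_m\int F\psi J\,e^{2\pi i(m\cdot\Phi+m'\cdot\Phi')}dq .
$$

By Lemma \ref{L-Subm} there is $m_0$, depending on $m'$, with the following property. For $|m|\ge m_0$ and small $\ell$, the gradient of the phase is at least $c|m|/\ell$ on the support of $\psi$, while its higher derivatives are $O(|m|/\ell)$. Integration by parts bounds these terms by $C_K(\ell/|m|)^K$ for every $K$, so their sum tends to $0$.

There remain finitely many terms. If $(m,m')\ne0$, the phase is $\ell^{-1}$ times an analytic function, plus a function bounded in $C^2$. By Lemma \ref{L-Indep}, the gradient of the analytic function vanishes only on a closed null set. We remove a neighborhood of that set of small measure and integrate by parts on the rest. This shows that the term tends to $0$. The term $(m,m')=0$ gives (\ref{LimI}).

Since (\ref{Iell}) is an integral of $F$ against a bounded function of $z$, the limit (\ref{LimI}) extends to all $F\in L^1$ by density.

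Let $\bP_\ell$ be the law of the record, restricted to the trajectories whose record lies in $\cX$ and which are $\de/2$-close to the corresponding history in the sense of Theorem \ref{T-Thin}. The probability of an initial overlap tends to $0$. Integrate (\ref{LimI}) in $\hat y$, and use (\ref{Jac}) and a partition of unity. We obtain
$$
\liminf_{\ell\to0}\int\Psi\,d\bP_\ell\ge\int\Psi\,d\bP\qquad\hbox{for all }0\le\Psi\in C_c(\cX).
$$
Now $\bP$ is a probability measure and $\bP_\ell$ has mass at most $1$. Hence $\bP_\ell\to\bP$ weakly. Histories with close records are close, except for the pair that is crossing. Skorokhod's representation theorem then gives the coupling, and Theorem \ref{T-Thin} is proved.

\section{The number of collisions}\label{S-Apriori}

In this section and the next, $\pi_t=\pi^N_t$ is the empirical measure of the crossing process on $[0,T]$ with initial density $f_0^{\otimes N}$. Constants depend on $d,T,f_0$, and $N$ is large. By the law of large numbers there is $\de_N\to0$ such that the event
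$$
\la\pi_0,\ln f_0\ra\le H(f_0)+\de_N,\qquad\la\pi_0,|v|^2\ra\le\la f_0,|v|^2\ra+\de_N
$$
has probability tending to $1$. We condition on it from now on. Then the energy is at most $CN$ at all times, and
\begin{equation}\label{Dom}
\bP\le e^{N(H(f_0)+o(1))}\,\bM .
\end{equation}

The index $c$ now runs through all crossings in $[0,T]$. We write $g_c$ for the incoming relative velocity, and $\th_c,\si_c$ for the incoming and outgoing directions, which are equal at a miss. Let $n$ be the number of collisions, and $n(\de)$ the number of those with $|\th_{c,1}|\le\de$. By (\ref{Dom}) and Lemma \ref{L-Rev} c), the expected number of crossings is finite for each $N$.

\begin{Prop}\label{P-Count}
One has $\bE n\le CN$, and $\displaystyle\lim_{\de\to0}\limsup_{N\to\infty}\frac{\bE n(\de)}N=0$.
\end{Prop}

\subsection{Loss of memory}

Condition on the trajectory of $z$ before crossing $c$ and on the marks of the earlier collisions. Let $k_c(d\si)$ be the conditional probability that $c$ is a collision with outgoing direction in $d\si$.

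\begin{Lem}\label{L-Memory}
For every initial state $z$ of energy at most $CN$,
$$
k_c\le(1+CN^{-1/2})\,k(\th_c,\cdot),\qquad\sum_c\|k_c-k(\th_c,\cdot)\|\le CN^{-1/2}\Big(n+\sum_cp(\th_c)\Big).
$$
\end{Lem}

\begin{proof}
The variables drawn for different pairs of flights are independent. The only information available about those of the crossing pair is that its $l$ previous crossings were misses. One has $l\le T|g_{c,1}|$, so that, by Lemma \ref{L-Grating} b),
$$
l\,p(\th_c)\le c_dT|g_c|/N\le CN^{-1/2}.
$$
Before this information is taken into account, each mark of the pair is uniform. This gives $k_c\le(1-lp(\th_c))^{-1}k(\th_c,\cdot)$.

If the flights are not twins, their marks are of the form $\xi+i\a$ with $(\xi,\a)$ uniform, and are pairwise independent. A union bound then gives $k_c\ge(1-lp(\th_c))k(\th_c,\cdot)$. Two twins cross at most $T|g_1|$ times, so the sum of $p(\th_c)$ over all crossings of twins is at most $CN^{-1/2}n$.
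\end{proof}

Since $\bE n=\bE\sum_c\|k_c\|$, and since $\si_c=\th_c$ at a miss, the lemma implies
\begin{equation}\label{Sump}
\bE\sum_cp(\th_c)\le2\bE n,\qquad\bE\sum_cp(\si_c)\le3\bE n .
\end{equation}

\subsection{A backward exponential inequality}

An \emph{observable} is a bounded function $G(t,x,v,v_*,v',v'_*)$ that is symmetric under exchange of the two particles. For a crossing $c$ we define two averages.
\begin{itemize}
\item $K_cG$ is the integral of $G$ over the outgoing direction against $k(\th_c,d\si)$, the incoming velocities being those of $c$.
\item $K^*_cG$ is the integral of $G$ over the incoming direction against $k(\si_c,d\th)$, the outgoing velocities being those of $c$.
\end{itemize}
Set
$$
W_t(G)=\sum_{\hbox{\scriptsize collisions in }[0,t]}G\ -\sum_{\hbox{\scriptsize crossings in }[0,t]}K^*_c(e^G-1).
$$

\begin{Lem}\label{L-Back}
There is a random variable $\cE\ge0$ with $\bE\cE\le C_GN^{-1/2}\bE n$, and $\cE=0$ if $G=0$, such that, for every measurable $\phi(x,v)$,
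$$
\bE\exp\big(W_t(G)-\cE+N\la\pi_t,\phi\ra\big)\le e^{N(H(f_0)+o(1))}\Big(\iint e^\phi dxdv\Big)^N .
$$
\end{Lem}

\begin{proof}
Start the process from a state $z$ of energy at most $CN$. At crossing $c$, the factor equal to $e^G$ at a collision and to $1$ at a miss has conditional mean $1+\int(e^G-1)dk_c$. By the inequality $1+s\le e^s$ and Lemma \ref{L-Memory}, the exponential of
$$
\sum_{\rm collisions}G-\sum_cK_c(e^G-1)-C_GN^{-1/2}\Big(n+\sum_cp(\th_c)\Big)
$$
has expectation at most $1$.

Apply this to the reversed trajectory on $[0,t]$, which has the measure $\bM$ by Lemma \ref{L-Rev} b). Since $k(-\si,-d\th)=k(\si,d\th)$, the expression above becomes $W_t(G)-\cE$, with $\cE=C_GN^{-1/2}(n+\sum p(\si_c))$ and the sums restricted to $[0,t]$. Multiply by $e^{N\la\pi_t,\phi\ra}$, integrate over the state at time $t$, and use (\ref{Dom}) and (\ref{Sump}).
\end{proof}

\begin{Lem}\label{L-Flat}
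There is a function $\vartheta(\de)$ tending to $0$ with $\de$ such that, for $N\ge N(\de)$,
$$
\bE n(\de)\le\vartheta(\de)\,(\bE n+N).
$$
\end{Lem}

\begin{proof}
Let $A$ be the set of $(\th,\si)$ with $|\th_1|\le\de$ and $|\si_1|>2|\th_1|$, and let $n_A$ be the number of collisions in $A$. By Lemmas \ref{L-Grating} c) and \ref{L-Memory} and by (\ref{Sump}),
$$
\bE n(\de)\le\bE n_A+C(\eps+\de)\bE n .
$$
Next, for $N\ge N(\de)$ and a.e. $\si$,
$$
k(\si,\{\th:(\th,\si)\in A\})\le\gamma\,p(\si),\qquad\hbox{where }\gamma=C(\sqrt\de+\varpi(\de)).
$$
This follows from Lemma \ref{L-Grating} c) if $|\si_1|\le\sqrt\de$, and from Lemma \ref{L-Grating} b) otherwise.

Take $G=M\indc_A$ with $e^M=\gamma^{-1/2}$, and $\phi=-|v|^2$, in Lemma \ref{L-Back}. Jensen's inequality, the energy bound and (\ref{Sump}) give
$$
M\,\bE n_A\le\big(3\gamma^{1/2}+C_MN^{-1/2}\big)\bE n+CN .
$$
As $\de\to0$ one has $\gamma\to0$ and $M\to\infty$, which proves the lemma.
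\end{proof}

\subsection{Interaction functionals}

\begin{Lem}\label{L-Conc}
For each $\mu>0$ there is $r>0$ such that the following holds for large $N$.

a) At each given time, with probability at least $1-e^{-N}$, no arc of length $2r$ contains more than $\mu N$ of the $x_i$.

b) Call a crossing crowded if some ball of radius $r$ contains more than $\mu N$ of the incoming velocities $v_1,\dots,v_N$. The expected number of crowded crossings is at most $1$.
\end{Lem}

\begin{proof}
The indicator function of the set of states of energy at most $CN$ is bounded by $e^{CN}\prod_ie^{-|v_i|^2}$. There are at most $2^N$ choices for the set of indices concerned. Hence the Lebesgue measure of the states excluded in a), and the flux measure of the crowded states, are at most $e^{CN}(Cr)^{\mu N-1}$. Use (\ref{Dom}) and Lemma \ref{L-Rev}, and take $r$ small.
\end{proof}

\begin{Lem}\label{L-Bony}
a) One has $\sum_c|g_{c,1}|\le CN^2$.

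b) For each $\mu>0$ there is $h>0$ such that, with probability tending to $1$, the sum of $|g_{c,1}|$ over the crossings in any time interval of length $h$ is at most $\mu N^2$.

c) Let $\mu,r$ be as in Lemma \ref{L-Conc}, let $\rho\le r/2$, and let $n_\rho$ be the number of collisions with $|g_c|>\rho$. Then
$$
\bE\sum_c|\th_{c,1}|\le CN^2+CN\,\bE\big(n_\rho+(\mu+\rho/r)\,n\big).
$$
\end{Lem}

\begin{proof}
Let $s$ be the odd function on $\bT$ equal to $1-2x$ for $0<x<1$. For an odd function $\beta$ on $\bR^d$, set
$$
B_\beta=\frac1{N^2}\sum_{i<j}s(x_i-x_j)\,\beta(v_i-v_j).
$$
We take $\beta(g)=g_1$ or $\beta(g)=g_1/|g|$. In both cases the energy bound shows that $B_\beta$ is bounded by $C$, and so is its time derivative between crossings.

At a crossing of $i$ and $j$ at the point $x$, the term of that pair passes from a negative to a positive value. It thus increases by at least $|\beta(g_c)|/N^2$. The other terms change by
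\begin{equation}\label{Third}
\frac1{N^2}\sum_{k\ne i,j}s(x-x_k)\big[\beta(v'_i-v_k)+\beta(v'_j-v_k)-\beta(v_i-v_k)-\beta(v_j-v_k)\big].
\end{equation}

For $\beta(g)=g_1$, the quantity (\ref{Third}) vanishes by conservation of momentum. This proves a).

To prove b), keep this $\beta$, and replace $s$ by the odd continuous function that is linear on $[-r,r]$ and equals $s$ elsewhere. The modified functional is continuous in time, with Lipschitz constant $C/r$. At any time when the conclusion of Lemma \ref{L-Conc} a) holds with parameters $\mu',r$, it differs from $B_\beta$ by at most $C\sqrt{\mu'}$, by the Cauchy-Schwarz inequality. Apply this on a grid of times of step $h$. The sum of $|g_{c,1}|/N^2$ over each cell is then at most $C(\sqrt{\mu'}+h/r)$. Choose $\mu'$, then $h$.

For $\beta(g)=g_1/|g|$, the quantity (\ref{Third}) vanishes at a miss and is always at most $4/N$ in modulus. Consider a collision that is not crowded and has $|g_c|\le\rho$. Each of the two velocities changes by at most $\rho$. At most $2\mu N$ of the $v_k$ lie within $r$ of $v_i$ or $v_j$, and for the others the bracket is $O(\rho/r)$. So (\ref{Third}) is at most $C(\mu+\rho/r)/N$ in modulus. Summing over the crossings and using Lemma \ref{L-Conc} b) gives c).
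\end{proof}

\subsection{Proof of Proposition \ref{P-Count}}

Put $m=\bE n/N$ and $\Theta=N^{-2}\bE\sum_c|\th_{c,1}|$. If $|\th_{c,1}|>\de$, Lemmas \ref{L-Grating} b) and \ref{L-Memory} give
\begin{equation}\label{Rate}
\|k_c\|\le\frac{C|\th_{c,1}|}{N\de^2}=\frac{C|g_{c,1}|}{N\de^2|g_c|}.
\end{equation}
Fix $\de_0$ with $\vartheta(\de_0)\le1/2$. By Lemma \ref{L-Flat} and (\ref{Rate}) with $\de=\de_0$,
$$
m\le C_0(1+\Theta).
$$
For any $\de$, Lemma \ref{L-Flat}, (\ref{Rate}) and Lemma \ref{L-Bony} a) give
$$
\bE n_\rho/N\le\vartheta(\de)(m+1)+C\de^{-2}\rho^{-1}.
$$
Inserting this in Lemma \ref{L-Bony} c), we obtain
$$
m\le C_{\de,\rho}+C_1\big(\vartheta(\de)+\mu+\rho/r\big)\,m ,
$$
where $C_1$ does not depend on $\de,\mu,\rho$. Choose $\de$ and $\mu$, then $r$, then $\rho$, so that the coefficient of $m$ on the right is at most $1/2$. Since $m$ is finite, it is bounded uniformly in $N$. The second assertion now follows from Lemma \ref{L-Flat}.

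\section{Proof of Theorem \ref{T-Main}}

We first prove the conclusion for the crossing process.

\smallskip\noindent\underline{Step 1: compactness.}
Describe a flight by its initial and final times $t_-\le t_+$, its velocity $v$, and the point $x_0\in\bT$ such that its position is $x_0+tu$. Set
$$
\Gamma^N=\frac1N\sum_{\rm flights}\de_{(t_-,t_+,x_0,v)},\qquad
R^N=\frac1{N^2}\sum_c|g_{c,1}|\big(\de_{(t,x,v,v_*)}+\de_{(t,x,v_*,v)}\big),
$$
where $(t,x,v,v_*)$ are the time, place and incoming velocities of $c$. The mass of $\Gamma^N$ is $1+2n/N$, and that of $R^N$ is bounded by Lemma \ref{L-Bony} a).

By Proposition \ref{P-Count} and Skorokhod's theorem, every subsequence has a further subsequence along which the processes can be realized on one probability space so that, almost surely:
\begin{itemize}
\item $n/N$ has a finite limit, and $\pi^N_0\to f_0$ weakly;
\item $\Gamma^N\to\Gamma$ and $R^N\to R$ vaguely;
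\item $\pi^N_t\to\pi^\infty_t$ weakly for each rational $t$.
\end{itemize}
By Lemma \ref{L-Bony} b), the measure $R$ gives no mass to any set $\{t=\hbox{const}\}$. It is enough to show that, along this subsequence, $\pi^N$ converges in probability, uniformly in time, to a random element of $\cS_T(f_0)$.

\smallskip\noindent\underline{Step 2: the limiting density.}
Take $G=0$ and $\phi=\phi_0-\lambda|v|^2$ in Lemma \ref{L-Back}, with $\phi_0$ bounded and continuous and $\lambda>0$. By Markov's inequality, almost surely,
\begin{equation}\label{Ent}
\la\pi^\infty_t,\phi_0\ra-\ln\iint e^{\phi_0-\lambda|v|^2}dxdv\le H(f_0)+C\lambda .
\end{equation}
Take the supremum over a suitable countable family of functions $\phi_0$, and let $\lambda\to0$. By the variational formula for the entropy, $\pi^\infty_t$ has a density, and $H(\pi_t^\infty)\le H(f_0)$.

For rational $t$, the image of $\indc_{t_-<t<t_+}\Gamma$ under $(x_0,v)\mapsto(x_0+tu,v)$ is at most $\pi^\infty_t$. Hence $\Gamma^+=\indc_{t_-<t_+}\Gamma$ has an absolutely continuous marginal in $(x_0,v)$. Write $\Gamma^+=\gamma(x_0,v;dt_-dt_+)\,dx_0dv$ and define
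$$
f(t,x,v)=\gamma\big(x-tu,v;\{t_-<t<t_+\}\big).
$$
If $t$ is not an atom of the marginals of $\Gamma$ in $t_-$ and $t_+$, then $\pi^N_t\to f_t$ vaguely, and so weakly by the energy bound. This excludes only countably many $t$.

\smallskip\noindent\underline{Step 3: the crossings.}
We claim that, on the set $\{u\ne u_*\}$,
\begin{equation}\label{Product}
R=(u-u_*)^2\,f(t,x,v)f(t,x,v_*)\,dtdxdvdv_* .
\end{equation}
Let $\psi\ge0$ be continuous with compact support in that set. For two flights, add up $|u-u_*|\psi$ over the points where their straight prolongations meet. Let $\psi^\circ$ be this sum restricted to the times lying in both open intervals $(t_-,t_+)$, and let $\bar\psi$ be the sum restricted to the times lying in both closed intervals. These are bounded, compactly supported functions of the two flights. The first is lower semicontinuous and the second is upper semicontinuous. Moreover
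$$
\la\Gamma^N\otimes\Gamma^N,\psi^\circ\ra\le\la R^N,\psi\ra\le\la\Gamma^N\otimes\Gamma^N,\bar\psi\ra .
$$
The same inequalities therefore hold for $\Gamma$ and $R$.

The change of variables from $(x_0,x_{0*})$ to the meeting point $(t,x)$ has Jacobian $|u-u_*|$. So $\la\Gamma\otimes\Gamma,\psi^\circ\ra$ is the integral of $\psi$ against the right-hand side of (\ref{Product}).

The functions $\psi^\circ$ and $\bar\psi$ differ only when an endpoint of one flight lies on the other. The flights passing through a given point of space-time form a $\Gamma^+$-null set. By Fubini's theorem, the difference therefore comes only from pairs of flights of zero duration located at the same time. That time must be an atom of the marginal of $\Gamma$ in $t_-$.

Hence $R$ is at least the right-hand side of (\ref{Product}), and exceeds it by a measure carried by countably many times. Since $R$ charges no single time, (\ref{Product}) follows.

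\smallskip\noindent\underline{Step 4: the collisions.}
Let $G$ be a continuous observable that vanishes unless $(v,v_*)$ lies in a compact subset of $\{u\ne u_*\}$. The difference
$$
\frac1N\sum_{\rm collisions}G-\frac1N\sum_c\int G\,dk_c
$$
is a martingale indexed by the crossings, with variance at most $C_G\bE n/N^2$. By Lemma \ref{L-Memory} and (\ref{Sump}), replacing $k_c$ by $k(\th_c,\cdot)$ costs $O(N^{-1/2})$ in expectation. By Lemmas \ref{L-Grating} b) and \ref{L-Bony} a),
$$
\frac1N\sum_cK_cG=\frac12\int\Big(\int G\,(g\cdot\om)_-d\om\Big)\frac{dR^N}{(u-u_*)^2}+o(1).
$$
Write $d\nu=\frac12(g\cdot\om)_-\,d\om dv_*dvdxds$. Using (\ref{Product}) and Doob's inequality, we conclude that
\begin{equation}\label{Flow}
\frac1N\sum_{\hbox{\scriptsize collisions in }[0,t]}G\ \to\ \int_{s\le t}G\,ff_*\,d\nu
\end{equation}
in probability, uniformly in $t\le T$. The sums $N^{-1}\sum K_cG$ have the same limit. Letting $G$ increase to $1$, we find $\int ff_*d\nu\le\lim n/N<\infty$. Thus $Q^\pm(f)\in L^1$.

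\smallskip\noindent\underline{Step 5: the equation.}
For $\phi\in C^1_c(\bT\times\bR^d)$, put $\Delta\phi=\phi'+\phi'_*-\phi-\phi_*$. One has the identity
$$
\la\pi^N_t,\phi\ra=\la\pi^N_0,\phi\ra+\int_0^t\la\pi^N_s,u\d_x\phi\ra ds+\frac1N\sum_{\hbox{\scriptsize collisions in }[0,t]}\Delta\phi .
$$
Let $\kappa(g)\in[0,1]$ be even and continuous, with compact support in $\{g_1\neq0\}$, and equal to $1$ when $|g_1|\ge\de|g|$ and $\rho\le|g|\le1/\rho$. Then (\ref{Flow}) applies to $G=\kappa\Delta\phi$.

We have $|\Delta\phi|\le C\min(1,|g|)$. By (\ref{Rate}) and Lemma \ref{L-Bony} a), the expected number of collisions with $|\th_{c,1}|>\de$ and $|g_c|>1/\rho$ is at most $CN\rho/\de^2$. Hence
$$
\frac1N\,\bE\sum_{\rm collisions}(1-\kappa)|\Delta\phi|\le C\Big(\frac{\bE n(\de)}N+\rho\frac{\bE n}N+\frac\rho{\de^2}\Big).
$$
Let $N\to\infty$, then $\rho\to0$, then $\de\to0$, using Proposition \ref{P-Count}. We obtain, in probability and uniformly in $t$,
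$$
\la\pi^N_t,\phi\ra\to\la f_0,\phi\ra+\int_0^t\Big(\la f_s,u\d_x\phi\ra+\la Q^+(f_s)-Q^-(f_s),\phi\ra\Big)ds .
$$

The left-hand side tends to $\la f_t,\phi\ra$ for a.e. $t$. Letting $\phi$ run through a countable dense set, we see that $f$ almost surely solves (\ref{Boltz}). Since $Q^\pm(f)\in L^1$, Duhamel's formula shows that $f\in C([0,T];L^1)$, after a change on a null set of times. By the energy bound, the convergence above implies
$$
\sup_{t\le T}\mathrm{dist}(\pi^N_t,f_t)\to0\quad\hbox{in probability.}
$$
Mass and momentum pass to the limit thanks to the energy bound. The energy inequality follows from lower semicontinuity.

\smallskip\noindent\underline{Step 6: the H Theorem.}
Let $t$ be rational, and let $G$ be a continuous observable with compact support in $\{u\ne u_*,\ u'\ne u'_*\}$. One has $|K_c^*(e^G-1)|\le C_G/N$, so the $n$ crossings that are collisions contribute $O(n/N^2)$ to $N^{-1}\sum K^*_c(e^G-1)$. At a miss, the incoming and outgoing velocities agree. There $K_c^*$ is $K_c$ applied to the observable with incoming and outgoing arguments exchanged. By Step 4 and the invariance of $\nu$ under this exchange,
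$$
\frac{W_t(G)}N\to\Lambda(G)=\int_{s\le t}\big(G\,ff_*-(e^G-1)f'f'_*\big)\,d\nu
$$
in probability. Also $\cE/N\to0$. Lemma \ref{L-Back} thus gives (\ref{Ent}) with $\Lambda(G)$ added on the left, and hence
$$
H(f_t)+\Lambda(G)\le H(f_0).
$$
The measures $ff_*\nu$ and $f'f'_*\nu$ are finite. By density, the supremum of $\Lambda(G)$ over a suitable countable family is
$$
\int_{s\le t}\Big(ff_*\ln\frac{ff_*}{f'f'_*}-ff_*+f'f'_*\Big)d\nu=\int_0^tD(f_s)ds .
$$
Lower semicontinuity of $H$ extends the inequality to every $t$. So $f\in\cS_T(f_0)$ almost surely. In particular this set is not empty, and the conclusion of Theorem \ref{T-Main} holds for the crossing process.

\smallskip\noindent\underline{Step 7: the spheres.}
For each $N$, apply Theorem \ref{T-Thin} with $F=f_0^{\otimes N}$, final time $N$ and $\de=1/N$. Let $\ell_N$ be the resulting threshold. If $\ell\le\ell_N$, then with probability at least $1-1/N$ the empirical measures of the spheres and of the crossing process stay within $5/N$ of each other on $[0,N]$. This completes the proof.

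\section{Proof of Theorem \ref{T-Unique}}

We adapt an argument from the spatially homogeneous theory \cite{Lu,MW}. Let $f\in\cS_T(f_0)$, and set
$$
h=\tilde f-f,\qquad f^\flat=\min(f,\tilde f),\qquad e(v)=1+|v|^2 .
$$
Write $Q^-(f)=fLf$, where $Lf=c_d\int|v-v_*|f_*dv_*$. Let $m(t)$ be the integrand in (\ref{Reg}). For every $j\ge0$,
\begin{equation}\label{Loss}
\iint e\tilde f\,Lj\,dxdv\le Cm(t)\iint ej\,dxdv .
\end{equation}
In particular $eQ^\pm(\tilde f)\in L^1$, so that $\tilde f$ conserves mass and energy. Therefore $\iint eh\ge0$, which gives
$$
\iint e|h|\le2\iint eh_+ .
$$

Both solutions are absolutely continuous along almost every characteristic. Since $Q^+$ is monotone,
$$
(\d_t+u\d_x)h_+\le Q^+(\tilde f)-Q^+(f^\flat)-\indc_{h>0}\big(\tilde fL\tilde f-f^\flat Lf\big).
$$
By (\ref{Loss}), each term on the right is integrable against $e$. The function $e$ is a collision invariant, so $Q^+$ may be replaced by $Q^-$ in the integral. The integrand becomes $e$ times
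$$
\tilde fL\tilde f-f^\flat Lf^\flat-\indc_{h>0}\big(\tilde fL\tilde f-f^\flat Lf\big)
=\indc_{h\le0}\,\tilde fLh_++\indc_{h>0}\,f^\flat Lh_-\le\tilde fL|h| .
$$
Using (\ref{Loss}) once more, we find
$$
\iint eh_+(t)\le C\int_0^tm(s)\iint eh_+(s)\,ds .
$$
Gronwall's lemma gives $h_+=0$, and so $f=\tilde f$. Since $\cS_T(f_0)$ is not empty, it equals $\{\tilde f\}$.

The convergence of $\pi^N$ now follows from Theorem \ref{T-Main}. The particles are exchangeable and the limit is deterministic, so the marginals converge to $\tilde f_t^{\otimes j}$ by \cite[Proposition I.2.2]{Sznitman}.

\end{document}
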